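\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gtemp}{\widehat{G}_{\mathrm{temp}}^{\,\prime}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\SSp}{SS}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Wave Front Sets of Arbitrary Unitary Representations]{Wave Front Sets of Arbitrary Unitary Representations of Reductive Groups}
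\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E46, 22E45, 43A85}
\keywords{Wave Front Set, Singular Spectrum, Orbit Method, Cohomological Induction, Plancherel Measure, Branching Problem}

\begin{abstract}
We show that the wave front set of any unitary representation of a real, reductive algebraic group is the asymptotic cone of a union of coadjoint orbits attached to its support. No temperedness or regularity is assumed. We also show that the wave front set and the singular spectrum of a unitary representation agree for every Lie group. As consequences, we obtain the optimal form of Harris's bound for integrals of singular representations, and the whole asymptotic support of the Plancherel measure of every homogeneous space for a reductive group.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a formula that Harris, He, and \'Olafsson \cite{HHO} proved for tempered representations and that Harris \cite{Ha} partly extended. We prove it for all unitary representations.

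Let $(\pi,V)$ be a nonzero unitary representation of a Lie group $G$ with Lie algebra $\mf g$. Its \emph{wave front set} and \emph{singular spectrum} are
$$\WF(\pi)=\overline{\bigcup_{u,v\in V}\WF_e(\pi(g)u,v)},\qquad \SSp(\pi)=\overline{\bigcup_{u,v\in V}\SSp_e(\pi(g)u,v)},$$
where $\WF_e$ and $\SSp_e$ are the smooth and analytic wave front sets of a function at the identity. These closed, invariant cones in $i\mf g^*$ go back to Howe \cite{How} and Kashiwara--Vergne \cite{KaV}. By convention they contain $0$, and the function $e^{\xi(X)}$ has frequency $\xi$. The \emph{asymptotic cone} $\AC(\Omega)$ of a nonempty set $\Omega\subset i\mf g^*$ consists of all limits of sequences $\xi_n/t_n$ with $\xi_n\in\Omega$ and $t_n\to\infty$.

By a \emph{real, reductive algebraic group} we mean an open subgroup $G$ of the real points of a connected reductive algebraic group. Write $\supp\pi\subset\widehat G$ for the support of $\pi$ in the unitary dual. The orbit method predicts that $\WF(\pi)$ is the asymptotic cone of the coadjoint orbits belonging to $\supp\pi$. This was proved for compact groups in \cite{KaV}, \cite{How}, and for tempered $\pi$ in Theorem 1.2 of \cite{HHO}. Beyond the tempered case, let $\Gtemp$ be the set of irreducible tempered representations with regular infinitesimal character, let $\widehat G_s$ be its complement in $\widehat G$, and let $i\mf g_s^*$ be the complement of the regular semisimple set. The main theorem of \cite{Ha} states that
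\begin{equation}\label{eq:harris}
\supp\pi\subset\widehat G_s\ \Longrightarrow\ \SSp(\pi)\subset i\mf g_s^*.
\end{equation}
This determines the regular semisimple part of $\WF(\pi)$ for every $\pi$. Harris and Oshima \cite{HO1}, \cite{HO2} went further by studying integrals of the representations attached to semisimple orbits with a fixed Levi type. Budde and Weich \cite{BW} proved the predicted formula for nilpotent groups.

To state the general formula, we must attach orbits to every $\sigma\in\widehat G$. Fix a Cartan involution $\theta$, with maximal compact subgroup $K$ and Cartan decomposition $\mf g=\mf k+\mf s$. Write $G(\xi)$ for the stabilizer of $\xi\in i\mf g^*$. A \emph{datum} is a triple $D=(\nu,\mf q,Z)$ of the following kind.
\begin{enumerate}
\item $\nu$ is an element of $i\mf s^*$. Put $M=G(\nu)$.
\item $\mf q=\mf l_\C+\mf u$ is a $\theta$-stable parabolic subalgebra of $\mf m_\C$. Put $L=N_M(\mf q)$.
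\item $Z\in\widehat L$ has real infinitesimal character $\chi-\rho(\mf u)$, and $\langle\chi,\alpha\rangle>0$ for every root $\alpha$ in $\mf u$.
\end{enumerate}
Decompose $\chi=\lambda+\chi_0$ along the center and the derived algebra of $\mf l$. We call $|\chi_0|$ the \emph{depth} of $D$, and we set
$$\pi(D)=\Ind_P^G\bigl(\mc L_{\mf q}(Z)\otimes e^\nu\bigr),\qquad \mc O(D)=G\cdot\bigl(\nu+\lambda+\WF(Z)\bigr).$$
Here $P$ is a parabolic subgroup with Levi factor $M$, and $\mc L_{\mf q}$ is cohomological induction. The element $\nu+\lambda$ is semisimple with stabilizer $L$, and $\WF(Z)\subset i\mf l^*$ is nilpotent. So $\mc O(D)$ is a finite union of coadjoint orbits.

Every $\sigma\in\widehat G$ is $\pi(D)$ for a datum whose depth is bounded in terms of $G$ alone (Lemma \ref{lem:exist}). Choose such data in any way that keeps the depth bounded, and put $\mc O_\sigma=\mc O(D)$. For $\sigma\in\Gtemp$ one may take $L$ to be a Cartan subgroup, and then $\mc O_\sigma$ is the Duflo--Rossmann orbit. When $Z$ is a character, $\mc O_\sigma$ is the semisimple orbit used in \cite{HO1}, \cite{HO2}.

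\begin{theorem}\label{thm:main}
Let $\pi$ be any nonzero unitary representation of a real, reductive algebraic group $G$. Let $\mc S$ be $\supp\pi$, or any dense subset of it. Then
$$\WF(\pi)=\SSp(\pi)=\AC\Bigl(\bigcup_{\sigma\in\mc S}\mc O_\sigma\Bigr).$$
\end{theorem}

The right side involves only the wave front sets of irreducible representations $Z$ whose infinitesimal character is bounded modulo the center. By \cite{Ro}, \cite{ScV}, these can be read off from associated varieties. Some input of this kind is unavoidable, since $\pi$ may be irreducible. The Theorem is proved in Sections 2 through 5.

Here is an example. Let $G=\operatorname{GL}(4,\R)$ and $L=\operatorname{GL}(2,\C)$, and identify $i\mf g^*$ with real matrices. Fix $Z$, and let $\pi$ be the direct sum of the representations $\mc L_{\mf q}(Z\otimes(\det/|\det|)^k)$ over all large $k$. If $Z$ is trivial, $\WF(\pi)$ is the closure of the set of $X$ with $X^2+c^2=0$ for some $c>0$. If $Z$ is a spherical complementary series, the equation becomes $(X^2+c^2)^2=0$. In both cases the whole cone lies in $i\mf g_s^*$.

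\bigskip

Our first application is the optimal form of (\ref{eq:harris}). Write $\xi_s$ for the semisimple part of $\xi$, and define
$$i\mf g^*_{\mathrm{nc}}=\{\xi\in i\mf g^*\mid [\mf g(\xi_s),\mf g(\xi_s)]\ \text{is noncompact}\}\subset i\mf g_s^*.$$
The inclusion is proper, for instance, for $\operatorname{Sp}(2n,\R)$ and $\operatorname{U}(n,1)$ with $n\geq2$.

\begin{corollary}\label{cor:singular}
If $\supp\pi\subset\widehat G_s$, or more generally if $\widehat G_s\cap\supp\pi$ is dense in $\supp\pi$, then
$$\SSp(\pi)\subset i\mf g^*_{\mathrm{nc}}.$$
If $[\mf g,\mf g]$ is noncompact, equality holds for some $\pi$ with $\supp\pi\subset\widehat G_s$.
\end{corollary}

We turn to induction problems. For a closed subgroup $H\subset G$, let $\pr\colon i\mf g^*\to i\mf h^*$ be the restriction map. Let $L^2(G/H)$ be the space of square integrable half densities on $G/H$.

\begin{corollary}\label{cor:induced}
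Let $H$ be any closed subgroup of a real, reductive algebraic group $G$. Then
$$\AC\Bigl(\bigcup_{\sigma\in\supp L^2(G/H)}\mc O_\sigma\Bigr)=\overline{G\cdot i(\mf g/\mf h)^*}.$$
Moreover, for every nonzero unitary representation $\tau$ of $H$,
$$\AC\Bigl(\bigcup_{\sigma\in\supp\Ind_H^G\tau}\mc O_\sigma\Bigr)\supset\overline{G\cdot\pr^{-1}(\WF(\tau))}.$$
\end{corollary}

When $G/H$ has an invariant density, Harris and Weich \cite{HW} proved the equality on the regular semisimple set, and proved it in full for tempered $L^2(G/H)$. When in addition $\mf h$ is algebraic, Harris and Oshima \cite{HO2} proved it on a dense open subset of the right side. The inclusion was obtained on the regular semisimple set in \cite{Ha}. The same restriction disappears from the result of \cite{Ha} on branching.

\begin{corollary}\label{cor:restricted}
Let $\pi$ be a nonzero unitary representation of a Lie group $G$, and let $H\subset G$ be a closed subgroup that is real, reductive algebraic. Then
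$$\AC\Bigl(\bigcup_{\sigma\in\supp\pi|_H}\mc O_\sigma\Bigr)\supset\overline{\pr(\WF(\pi))}.$$
\end{corollary}

The earlier proofs for reductive groups rest on character formulas. Ours rests on approximate eigenvectors. Fix an orthonormal basis $X_1,\dots,X_\ell$ for an inner product on $\mf g$, and define
$$d_\pi(\xi)=\inf\Bigl\{\Bigl(\sum_j\|\pi(X_j)v-\xi(X_j)v\|^2\Bigr)^{1/2}\ \Big|\ v\in V^\infty,\ \|v\|=1\Bigr\}.$$

\begin{theorem}\label{thm:lie}
For every nonzero unitary representation $\pi$ of every Lie group,
$$\WF(\pi)=\SSp(\pi)=\Bigl\{\xi\in i\mf g^*\ \Big|\ \liminf_{t\to\infty}d_\pi(t\xi)/t=0\Bigr\}.$$
\end{theorem}

To our knowledge, the first equality was previously known only in cases where both sides had been computed.

We close with two remarks. First, the use of localized vectors and rescaled orbits is in the spirit of Nelson and Venkatesh \cite{NV}, who treat tempered representations, and of \cite{BW}. The two main new steps are Lemma \ref{lem:rigid}, which passes from one scale to all larger scales, and Proposition \ref{prop:coh}, which handles cohomological induction.

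Second, Theorem \ref{thm:main} extends to a group containing $G$ as a normal subgroup of finite index, such as the real points of a disconnected reductive group. One defines $\mc O_\sigma$ as the union over the constituents of $\sigma|_G$. We do not treat nonlinear covering groups.

\section{On Approximate Eigenvectors}

In this section $G$ is any Lie group. The function $d_\pi$ is $1$-Lipschitz. Replacing $v$ by $\pi(g)v$ shows that
\begin{equation}\label{eq:inv}
d_\pi(g\cdot\xi)\leq\|\Ad(g^{-1})\|\,d_\pi(\xi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
Call the set on the right $\mc C$. It is a closed cone containing $0$. Since $\WF(\pi)\subset\SSp(\pi)$, it suffices to prove $\mc C\subset\WF(\pi)$ and $\SSp(\pi)\subset\mc C$.

Suppose $\xi\notin\WF(\pi)$. By Theorem 1.4 of \cite{How} (see Proposition 2.4 and Lemma 2.5 of \cite{HHO}), there are a neighborhood $\Omega$ of $\xi$ and $\varphi\in C_c^\infty(\mf g)$ with $\varphi(0)=1$ such that the operator norm of
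$$I(t,\eta)=\int_{\mf g}\varphi(X)e^{-t\eta(X)}\pi(\exp X)\,dX$$
decays rapidly in $t$, uniformly for $\eta\in\Omega$. Choose $a\in C_c^\infty(\Omega)$ with $a(\xi)=1$. Put $\hat a(X)=\int a(\eta)e^{-\eta(X)}d\eta$, with $d\eta$ dual to $dX$. Then
$$T_t:=t^\ell\int a(\eta)I(t,\eta)\,d\eta=\int_{\mf g}\varphi(X/t)\,\hat a(X)\,\pi(\exp(X/t))\,dX$$
tends to $0$ in norm. If $\xi\in\mc C$, there are $t_n\to\infty$ and smooth unit vectors $v_n$ such that, for every $X$,
$$\|\pi(\exp(X/t_n))v_n-e^{\xi(X)}v_n\|\leq\|\pi(X)v_n/t_n-\xi(X)v_n\|\to0.$$
Dominated convergence gives $(T_{t_n}v_n,v_n)\to\int\hat a(X)e^{\xi(X)}dX=1$, a contradiction. Hence $\mc C\subset\WF(\pi)$.

Now suppose $\xi\notin\mc C$, so that $d_\pi(t\xi)\geq ct$ for some $c>0$ and all large $t$. Put $\kappa=c/(4\ell)$ and
$$\Phi(X)=\eta(X)+\sum_j(X-Y,X_j)^2,$$
with parameters $\eta\in i\mf g^*$ and $Y\in\mf g$. Let $\widetilde X_j$ be the right invariant vector field of $X_j$ in exponential coordinates. It is analytic and equals $\partial_j$ at $0$. Choose $\delta>0$ so small that $\widetilde X_j$ is holomorphic near the closure of the complex ball $B_{2\delta}$, and that
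$$b_j:=\widetilde X_j\Phi-\xi(X_j)\quad\text{satisfies}\quad|b_j|\leq\kappa\ \text{ on }B_{2\delta}$$
whenever $|Y|\leq\delta/4$ and $|\eta-\xi|\leq\delta$. Fix $\varphi\in C_c^\infty(\{|X|<\delta\})$ equal to $1$ for $|X|\leq\delta/2$, and fix $u\in V$. For $a$ holomorphic on $B_r$, with $\delta\leq r\leq2\delta$, define the smooth vector
$$w(a)=\int_{\mf g}\varphi(X)a(X)e^{-t\Phi(X)}\pi(\exp X)u\,dX.$$
Let $F(r)$ be the supremum of $\|w(a)\|$ over such $a$ with $|a|\leq1$. It is bounded independently of $t,Y,\eta$. For $|a|\leq1$, integration by parts gives
$$(\pi(X_j)-t\xi(X_j))w(a)=w\bigl(tb_ja-\widetilde X_ja-(\operatorname{div}\widetilde X_j)a\bigr)+O(e^{-t\delta^2/16}),$$
where the error comes from $\widetilde X_j\varphi$. By Cauchy's estimates, the new amplitude is at most $\kappa t+C_1/s$ on $B_{r-s}$ for small $s>0$. Take $s=C_1/(\kappa t)$. Since $ct\|w(a)\|\leq\sum_j\|(\pi(X_j)-t\xi(X_j))w(a)\|$, we obtain
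$$F(r)\leq\tfrac12F(r-s)+Ce^{-t\delta^2/16}\qquad(\delta+s\leq r\leq2\delta).$$
Iterating $\lfloor\delta/s\rfloor$ times shows that $\|w(1)\|$ decays exponentially in $t$, uniformly in $Y$ and $\eta$. By the Bros--Iagolnitzer description of the analytic wave front set (\cite{Sj}, or Definition 2.2 of \cite{HHO}), $\xi\notin\SSp_e(\pi(g)u,v)$ for every $v$. As $\mc C$ is closed, $\SSp(\pi)\subset\mc C$.
\end{proof}

\begin{lemma}\label{lem:weak}
If $\mc S$ is dense in $\supp\pi$, then $d_\pi=\inf_{\sigma\in\mc S}d_\sigma$.
\end{lemma}

\begin{proof}
Let $*$ be the conjugate linear anti-involution of $U(\mf g_\C)$ with $X^*=-X$ for $X\in\mf g$. Put $\Delta=\sum_j(X_j-\xi(X_j))^*(X_j-\xi(X_j))$. The vectors $\pi(\varphi)v$, with $\varphi$ a smooth, compactly supported density, are dense in $V^\infty$. So $d_\pi(\xi)\geq c$ if and only if $\pi(\varphi^**(\Delta-c^2)*\varphi)\geq0$ for all $\varphi$. A self-adjoint element of $C^*(G)$ is positive in $\pi$ exactly when its negative part lies in $\ker\pi$. Finally, $\ker\pi=\bigcap_{\sigma\in\mc S}\ker\sigma$ (see Chapters 3 and 8 of \cite{Di}).
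\end{proof}

\section{On Limit Sets}

From now on $G$ is real, reductive algebraic. Fix a $G$-invariant, $\theta$-invariant form $\langle\,,\rangle$ on $\mf g$, negative definite on $\mf k$ and positive definite on $\mf s$. We use it to identify $i\mf g^*$ with $i\mf g$, and we use the $K$-invariant inner product $-\langle X,\theta Y\rangle$ for all norms. Thus $i\mf l^*\subset i\mf g^*$ for each $\theta$-stable subalgebra $\mf l$, and $\langle\lambda,\lambda\rangle=|\lambda|^2$ on $i\mf k^*$.

To avoid passing to subsequences, we take all limits in $n$ along a fixed nonprincipal ultrafilter. Bounded sequences then converge, and a sequence with finitely many values is constant for \emph{almost all} $n$, meaning all $n$ in a member of the ultrafilter. The symbols $O$ and $o$ refer to this limit. We always assume $t_n\to\infty$.

For a nonempty set $\Omega\subset i\mf g^*$, put $d_\Omega=\dist(\cdot,\Omega)$. If $x_n$ is a sequence of unitary representations or of nonempty sets, define its \emph{limit set} at scale $t_n$ to be
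$$\Lim(x_n,t_n)=\{\xi\in i\mf g^*\mid d_{x_n}(t_n\xi)/t_n\to0\}.$$
It is closed and may be empty. It is $G$-invariant for representations, by (\ref{eq:inv}), and for invariant sets. For sets, local compactness gives
\begin{equation}\label{eq:dist}
d_{x_n}(t_n\xi)/t_n\longrightarrow\dist(\xi,\Lim(x_n,t_n)).
\end{equation}
Our first goal is the same statement for irreducible representations.

Let $\mc R\subset U(\mf g_\C)[h]$ be the algebra generated by $h$ and $h\mf g$, with $h^*=h$. The \emph{symbol} map sends $h$ to $0$ and $hX$ to the function $\xi\mapsto\xi(X)$. It is a $*$-homomorphism onto the polynomials on $i\mf g^*$, with kernel $h\mc R$. For $A\in\mc R$, write $a$ for its symbol and $A_n$ for its value at $h=1/t_n$.

Let $\mf t\subset\mf k$ be maximal abelian. The \emph{size} of a $K$-type is the largest norm of its $\mf t$-weights, and the weights of that norm are called \emph{extremal}. For $(\sigma,V)\in\widehat G$, let $V[r]$ be the finite dimensional sum of the $K$-isotypic components of size at most $r$. There is a constant $c>0$ with $\mf gV[r]\subset V[r+c]$. In terms of the Casimir elements of $\mf g$ and $\mf k$, we have $-\sum X_j^2=2\Omega_K-\Omega_G$. So if $\sigma$ has infinitesimal character $\chi$, then
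\begin{equation}\label{eq:bound}
\|\sigma(X)v\|\leq C|X|(1+r+|\chi|)\|v\|\qquad(v\in V[r]).
\end{equation}

In the next two Lemmas, $(\sigma_n,V_n)\in\widehat G$ has infinitesimal character $\chi_n=O(t_n)$, and $\Lambda=\Lim(\sigma_n,t_n)$.

\begin{lemma}\label{lem:measure}
\begin{enumerate}
\item If $v_n\in V_n[Rt_n]$ are unit vectors, there is a compactly supported probability measure $m$ on $\Lambda$ with $(A_nv_n,v_n)\to\int a\,dm$ for all $A\in\mc R$.
\item Formula (\ref{eq:dist}) holds for $x_n=\sigma_n$.
\item If $\xi\in\Lambda$, then for some $R$ and $v_n$ the measure $m$ is the point mass at $\xi$. Moreover, $\xi_s$ lies in the complex conjugacy class $\lim\chi_n/t_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the bounded sequences $w_n\in V_n[Rt_n+c']$, where $c'$ may depend on the sequence but not on $n$. Give them the semi-inner product $\lim(w_n,w_n')$, and form the associated Hilbert space. By (\ref{eq:bound}), $\mc R$ acts on it by bounded operators, and $h$ acts by zero. Hence the $hX_j$ are commuting skew-adjoint operators. Let $m$ be their joint spectral measure at the vector $(v_n)$. A point of its support is an approximate joint eigenvalue, so it lies in $\Lambda$.

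(2) Put $\delta=\lim d_{\sigma_n}(t_n\xi)/t_n$. The Lipschitz property gives $\delta\leq\dist(\xi,\Lambda)$. For the converse assume $\delta<\infty$, and choose smooth unit vectors $u_n$ with
$$\sum_j\|\sigma_n(X_j)u_n/t_n-\xi(X_j)u_n\|^2\to\delta^2.$$
Let $P_r$ be the orthogonal projection to $V_n[r]$. We have $(\Omega_Ku_n,u_n)\leq Ct_n^2$, so $\|P_ru_n\|^2\geq1-C/R^2$ for $r\geq Rt_n$. By the pigeonhole principle, there is $r_n\in[Rt_n,2Rt_n]$ with $(P_{r_n+c}-P_{r_n-c})u_n\to0$. The commutator $[\sigma_n(X),P_{r_n}]$ depends only on this component of $u_n$. Hence (\ref{eq:bound}) gives $[\sigma_n(X)/t_n,P_{r_n}]u_n\to0$. Apply (1) to the normalizations $v_n$ of $P_{r_n}u_n$. We get
$$\dist(\xi,\Lambda)^2\leq\int|\eta-\xi|^2\,dm(\eta)\leq\frac{\delta^2}{1-C/R^2}.$$
Now let $R\to\infty$.

(3) If $\delta=0$, the last inequality shows that $m$ is the point mass at $\xi$. An invariant polynomial $p$ on $\mf g_\C^*$ is the symbol of a central element of $\mc R$, which acts on $\sigma_n$ by $p(\chi_n/t_n)+o(1)$. So $p(\xi)=\lim p(\chi_n/t_n)$.
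\end{proof}

In particular, $\WF(\sigma)$ is nilpotent for $\sigma\in\widehat G$, as is well known. The next Lemma detects $\Lambda$ by eigenvalues, which can be computed without knowing the inner product.

\begin{lemma}\label{lem:eigen}
Let $A\in\mc R$ be $K$-invariant and self-adjoint.
\begin{enumerate}
\item If $a$ has a zero in $\Lambda$, there are $K$-types $F_n$ of size $O(t_n)$ and eigenvalues $s_n\to0$ of $A_n$ on the $F_n$-isotypic component of $V_n$.
\item Conversely, suppose such $F_n$ and $s_n$ exist, and let $\mu_n$ be any extremal weight of $F_n$. Then some $\eta\in\Lambda$ satisfies $a(\eta)=0$ and $\eta|_{\mf k}=\lim\mu_n/t_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the vectors of Lemma \ref{lem:measure}(3) satisfy $\|A_nv_n\|\to0$. The operator $A_n$ is self-adjoint on $V_n[Rt_n]$ and preserves isotypic components, so it has an eigenvalue tending to $0$.

For (2), the eigenspace contains a copy of $F_n$. Choose a unit vector $v_n$ of weight $\mu_n$ in it, and put $\mu=\lim\mu_n/t_n$. Apply Lemma \ref{lem:measure}(1) to $A^2$, to $h\mf t$, and to $h^2\Omega_K$. We find $a(\eta)=0$ and $\eta|_{\mf t}=\mu$ on the support of $m$, and $\int|\eta|_{\mf k}|^2dm=|\mu|^2$. Hence $\eta|_{\mf k}=\mu$ on the support of $m$.
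\end{proof}

Real $K$-invariant polynomials are finitely generated and separate $K$-orbits. Taking a sum of squares and symmetrizing, we obtain for every $\xi\in i\mf g^*$ a $K$-invariant, self-adjoint $A\in\mc R$ whose symbol has zero set $K\cdot\xi$. We call $A$ a \emph{test element} for $\xi$.

\begin{lemma}\label{lem:tensor}
Let $\sigma,\sigma'\in\widehat G$, and let $F$ be a finite dimensional representation of $G$. If the $(\mf g,K)$-module of $\sigma'$ is a subquotient of that of $\sigma\otimes F$, then $\WF(\sigma')\subset\WF(\sigma)$.
\end{lemma}

\begin{proof}
Let $\xi\in\WF(\sigma')$. By Theorem \ref{thm:lie}, $\xi\in\Lim(\sigma',t_n)$ for some $t_n$. Let $A$ be a test element for $\xi$. By Lemma \ref{lem:eigen}(1), $A_n$ has an eigenvector in $V_\sigma[Rt_n]\otimes F$, for some $R$, with eigenvalue $o(1)$. On this space $A_n-A_n\otimes1$ has norm $O(1/t_n)$, by (\ref{eq:bound}). Since $A_n\otimes1$ is self-adjoint, it too has an eigenvalue $o(1)$. Lemma \ref{lem:eigen}(2) gives $\xi\in\Lim(\sigma,t_n)\subset\WF(\sigma)$.
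\end{proof}

We end this section by comparing different scales. In the next Lemma, an \emph{object} $x$ is one of two things. It is an element of $\widehat G$ with infinitesimal character $\chi$, or a nonempty invariant subset of $i\mf g^*$ whose semisimple parts all lie in one complex conjugacy class $\chi$. Put $r(x)=1+|\chi|$. Let $\mc N(x)$ be $\WF(x)$ in the first case and $\AC(x)$ in the second.

\begin{lemma}\label{lem:rigid}
Let $x_n$ and $y_n$ be sequences of objects.
\begin{enumerate}
\item If $r(x_n)=o(t_n)$, then $\Lim(x_n,t_n)=\mc N(x_n)$ for almost all $n$.
\item If $r(x_n)$ and $r(y_n)$ are $O(t_n)$ and $\Lim(x_n,t_n)=\Lim(y_n,t_n)$, then $\mc N(x_n)=\mc N(y_n)$ for almost all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the closed unit ball of $i\mf g^*$, with the supremum norm, consider the functions
$$f_{x,t}(\xi)=\min(1,d_x(t\xi)/t),\qquad f_{\mc N}(\xi)=\min(1,\dist(\xi,\mc N)).$$
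Here $\mc N$ runs over the closed invariant subsets of the nilpotent cone, including the empty set. There are finitely many nilpotent orbits, and each is a cone. So the $f_{\mc N}$ are finite in number and distinct. Choose $\epsilon>0$ so that their mutual distances exceed $3\epsilon$.

If $r(x_n)=o(t_n)$, then $\mc N=\Lim(x_n,t_n)$ is nilpotent and $f_{x_n,t_n}\to f_{\mc N}$, by (\ref{eq:dist}) and Lemma \ref{lem:measure}. The convergence is uniform because the functions are $1$-Lipschitz. Arguing by contradiction, we obtain a constant $C$ such that, for every object $x$ and every $t\geq Cr(x)$, the function $f_{x,t}$ is within $\epsilon$ of some $f_{\mc N}$. Since $f_{x,t}$ is continuous in $t$, this $\mc N$ does not depend on $t$. Now fix $x$ and let $t\to\infty$. Every limit is of the form $f_{\mc N'}$, so it equals $f_{\mc N}$. By Theorem \ref{thm:lie}, or by the definition of $\AC$, we get $\mc N=\mc N(x)$. Thus
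$$\|f_{x,t}-f_{\mc N(x)}\|\leq\epsilon\qquad\text{for all }t\geq Cr(x).$$
This proves (1). For (2), apply the inequality at $t=st_n$ for a large constant $s$. By (\ref{eq:dist}), the functions $f_{x_n,st_n}$ and $f_{y_n,st_n}$ have the same limit.
\end{proof}

\section{On Limit Sets of Induced Representations}

Let $\mf q=\mf l_\C+\mf u$ be a $\theta$-stable parabolic subalgebra of $\mf g_\C$. Put $L=N_G(\mf q)$ and $S=\dim(\mf u\cap\mf k_\C)$. We identify irreducible unitary representations with their Harish-Chandra modules. Following Chapter V of \cite{KV}, for an $(\mf l,L\cap K)$-module $Z$ we set
$$Z^\#=Z\otimes\textstyle\bigwedge^{\mathrm{top}}\mf u,\qquad\mc M(Z)=U(\mf g_\C)\otimes_{U(\overline{\mf q})}Z^\#,\qquad\mc L_{\mf q}(Z)=\Pi_S(\mc M(Z)),$$
where $\Pi_S$ is the derived Bernstein functor. If $Z$ has infinitesimal character $\chi-\rho(\mf u)$, then $\mc L_{\mf q}(Z)$ has infinitesimal character $\chi$. We call $\chi$ \emph{good} for $\mf q$ if $\operatorname{Re}\langle\chi,\alpha\rangle>0$ for all roots $\alpha$ in $\mf u$. We use the following standard facts.

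\begin{enumerate}
\item[(F1)] For good $\chi$, the functor $\mc L_{\mf q}$ is exact on modules of finite length and preserves irreducibility. For irreducible $Z$, the module $\mc L_{\mf q}(Z)$ is unitary if and only if $Z$ is (Theorems 1.2 and 1.3 of \cite{Vo84}).

\item[(F2)] If $\mf q\subset\mf q'=\mf l'_\C+\mf u'$ and $\chi$ is good for $\mf q'$, then $\mc L_{\mf q}(Z)\simeq\mc L_{\mf q'}(\mc L_{\mf q\cap\mf l'_\C}(Z))$ (Corollary 11.86 of \cite{KV}, with the vanishing theorem in the good range).

\item[(F3)] Let $Z$ be irreducible with $\chi$ real and good, and put $Z_k=Z\otimes(\bigwedge^{\mathrm{top}}\mf u)^{\otimes k}$ for $k\geq0$. Then $\mc L_{\mf q}(Z)$ is a direct summand of $\mc L_{\mf q}(Z_k)\otimes F^*$ for a finite dimensional representation $F$ of $G$ (Theorem 7.237 of \cite{KV}). By adjunction, $\mc L_{\mf q}(Z_k)$ embeds in $\mc L_{\mf q}(Z)\otimes F$.

\item[(F4)] As a $K$-module, $\mc L_{\mf q}(Z)$ is obtained by applying $\Pi_S$ to the $(\mf k,L\cap K)$-module $\mc M(Z)$. For a $K$-type $F$, the space $\Hom_K(F,\mc L_{\mf q}(Z))$ is naturally a subquotient of
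$$\Hom_{L\cap K}\bigl(F,\textstyle\bigwedge^S(\mf k/\mf l\cap\mf k)_\C\otimes\mc M(Z)\bigr),$$
namely the homology in degree $S$ of the relative Lie algebra complex. An element of $U(\mf g_\C)^K$ acts on $\mc L_{\mf q}(Z)$ by the map induced from its action on $\mc M(Z)$ (Chapters II and III of \cite{KV}; compare Section 6.3 of \cite{Wa}).

\item[(F5)] Choose positive roots for $\mf k$ containing those in $\mf u$. Let $E\subset Z^\#$ be an irreducible $(L\cap K)$-submodule with highest weight $\mu$, and suppose $\mu'=\mu-2\rho(\mf u\cap\mf k_\C)$ is dominant for $\mf k$. Then $\Pi_S$ takes the map $U(\mf k_\C)\otimes_{U(\overline{\mf q}\cap\mf k_\C)}E\to\mc M(Z)$ to an injection, whose image contains a $K$-type of highest weight $\mu'$ (Corollary 5.72 and Theorem 5.80 of \cite{KV}). This is the bottom layer map.
\end{enumerate}

The last assertion of (F4) holds in degree zero because $U(\mf g_\C)^K$ commutes with the Hecke algebra of $K$. It passes to derived functors because a projective $(\mf g,L\cap K)$-module is projective over $(\mf k,L\cap K)$.

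\begin{proposition}\label{prop:coh}
Let $\lambda\in i\mf k^*$, and let $\mf q$ be the sum of the nonnegative eigenspaces of $\ad\lambda$, so that $L=G(\lambda)$. Let $Z_n\in\widehat L$ have infinitesimal character $\chi_n-\rho(\mf u)$, with $\chi_n$ good and $\chi_n/t_n\to\lambda$. Then
$$\Lim(\mc L_{\mf q}(Z_n),t_n)=G\cdot\Lim(Z_n,t_n).$$
\end{proposition}

We need some preparation. Let $H\in i\mf k$ correspond to $\lambda$, and choose $\mf t$ with $H\in i\mf t$. Then $H$ acts on $Z_n^\#$ by a scalar $c_n$, and $c_n/t_n\to|\lambda|^2$. The representation $Z_n^\#$ is unitary and has the same limit set as $Z_n$. We have $\mc M(Z_n)=U(\mf u)\otimes Z_n^\#$. Let $U(\mf u)_{\leq m}$ be the sum of the eigenspaces of $\ad H$ in $U(\mf u)$ with eigenvalue at most $m$.

Let $\gamma\colon U(\mf g_\C)^H\to U(\mf l_\C)$ be the Harish-Chandra projection. Its kernel is
$$\mf uU(\mf g_\C)\cap U(\mf g_\C)^H=U(\mf g_\C)\overline{\mf u}\cap U(\mf g_\C)^H,$$
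which is stable under $*$. Suppose $A\in\mc R$ is $K$-invariant and self-adjoint. Then $\gamma(A)$ is an $(L\cap K)$-invariant, self-adjoint element of the algebra $\mc R$ for $\mf l$, with symbol $a|_{i\mf l^*}$. On $1\otimes Z_n^\#$, the element $A_n$ acts by $\gamma(A)_n$. The next Lemma says that this remains approximately true far above $1\otimes Z_n^\#$.

\begin{lemma}\label{lem:verma}
Let $0\leq m_n=o(t_n)$. If $A_n$ has an eigenvector in $U(\mf u)_{\leq m_n}\otimes Z_n^\#[Rt_n]$ with eigenvalue $s_n$, then $\gamma(A)_n$ has an eigenvalue $s_n+o(1)$ on $Z_n^\#[Rt_n]$.
\end{lemma}

\begin{proof}
We often drop the index $n$. Put $\varrho=\sqrt{(m+1)t}$, so that $m+1=o(\varrho)$ and $\varrho=o(t)$. Choose a basis $Y_i$ of $\mf u$ consisting of eigenvectors of $\ad H$. For a word $I$ of length $|I|$, let $Y_I$ be the corresponding product. Define
$$\|w\|=\inf\Bigl\{\sum_I\varrho^{|I|}\|z_I\|\ \Big|\ w=\sum_IY_I\otimes z_I\Bigr\}\qquad(w\in U(\mf u)\otimes Z^\#).$$
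This is a norm, because each eigenspace of $\ad H$ contains only finitely many words. Left multiplication by $Y_i$ has norm at most $\varrho$. If $w\in U(\mf u)_{\leq m'}\otimes Z^\#[r]$, the infimum may be taken over expansions within this subspace.

For $X\in\mf g_\C$, let $X_{\mf l}$ be its component in $\mf l_\C$. Fix $R'>R$. Let $\epsilon_k$ be the least number such that
$$\|X(Y_I\otimes z)-Y_I\otimes X_{\mf l}z\|\leq\epsilon_k\varrho^k|X|\,\|z\|$$
for all $X\in\overline{\mf q}$, $|I|=k$, and $z\in Z^\#[R't]$. Then $\epsilon_0=0$. For general $X\in\mf g_\C$, split $X$ along $\mf u+\overline{\mf q}$ and use (\ref{eq:bound}) for $L$. This gives
$$\|X(Y_I\otimes z)\|\leq C(t+\epsilon_k)\varrho^k|X|\,\|z\|.$$
For $X\in\overline{\mf q}$ we have the identity
\begin{multline*}
X(Y_iY_I\otimes z)-Y_iY_I\otimes X_{\mf l}z\\
=Y_i\bigl(X(Y_I\otimes z)-Y_I\otimes X_{\mf l}z\bigr)+[X,Y_i](Y_I\otimes z).
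\end{multline*}
Hence $\epsilon_{k+1}\leq\epsilon_k+C'(t+\epsilon_k)/\varrho$, and so
$$\epsilon_k\leq t\bigl((1+C'/\varrho)^k-1\bigr).$$
This is $o(t)$ for $k=O(m+1)$. Elements of $\mf u$ have norm $O(\varrho)=o(t)$. We conclude that, for each constant $c'$ and each $X\in\mf g_\C$,
$$X/t=1\otimes X_{\mf l}/t+o(1)\quad\text{in norm on }U(\mf u)_{\leq m+c'}\otimes Z^\#[R't].$$

The identity above also shows, by induction, that $\mf g$ maps $U(\mf u)_{\leq m'}\otimes Z^\#[r]$ into $U(\mf u)_{\leq m'+c}\otimes Z^\#[r+c]$ for a constant $c$. So we may multiply finitely many of these approximations. Write $A$ as a noncommutative polynomial in $h$ and the $hX_j$, and replace each $X_j$ by $(X_j)_{\mf l}$. The result has the same symbol as $\gamma(A)$, so it differs from $\gamma(A)$ by a multiple of $h$. Therefore
$$A_n=1\otimes\gamma(A)_n+o(1)\quad\text{in norm on }U(\mf u)_{\leq m}\otimes Z^\#[Rt].$$
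The given eigenvector $w$ thus satisfies $\|(1\otimes(\gamma(A)_n-s_n))w\|=o(1)\|w\|$.

Let $\delta_n$ be the distance from $s_n$ to the spectrum of the self-adjoint operator $\gamma(A)_n$ on $Z^\#[Rt]$. If $\delta_n>0$, then $(\gamma(A)_n-s_n)^{-1}$ has norm $1/\delta_n$. By the definition of our norm, $1\otimes(\gamma(A)_n-s_n)^{-1}$ has norm at most $1/\delta_n$. Hence $\delta_n\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coh}]
Put $\sigma_n=\mc L_{\mf q}(Z_n)$, which lies in $\widehat G$ by (F1). Write $\Lambda_G=\Lim(\sigma_n,t_n)$ and $\Lambda_L=\Lim(Z_n,t_n)$. By Lemma \ref{lem:measure}(3), each point of $\Lambda_L$ has the form $\lambda+e$ with $e\in i\mf l^*$ nilpotent. Such an $e$ is orthogonal to $\lambda$, and it can be made arbitrarily small by conjugating under $L$.

We first show $\Lambda_L\subset\Lambda_G$, using the bottom layer as in \cite{SpV}. Let $\xi=\lambda+e\in\Lambda_L$. We may assume $|e|$ is small. Let $A$ be a test element for $\xi$. By Lemma \ref{lem:eigen}(1) for $L$, there are irreducible $(L\cap K)$-submodules $E_n\subset Z_n^\#$ of size $O(t_n)$ on which $\gamma(A)_n$ acts by scalars $s_n\to0$. Let $\mu_n$ be a highest weight of $E_n$. By Lemma \ref{lem:eigen}(2), $\lim\mu_n/t_n=\eta|_{\mf k}$ for some $\eta=\lambda+e'\in\Lambda_L\cap K\cdot\xi$. Since $|\eta|=|\xi|$, we have $|e'|=|e|$. So $\mu_n/t_n$ is close to $\lambda$, and $\mu_n-2\rho(\mf u\cap\mf k_\C)$ is dominant for $\mf k$ for almost all $n$.

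The element $A_n$ acts by $s_n$ on $U(\mf k_\C)E_n\subset\mc M(Z_n)$. By (F4) and (F5), it has the eigenvalue $s_n$ on a $K$-type of $\sigma_n$ of size $O(t_n)$. Lemma \ref{lem:eigen}(2) for $G$ now gives $\xi\in\Lambda_G$. Hence $G\cdot\Lambda_L\subset\Lambda_G$.

For the converse, let $F_n$ be any $K$-type of $\sigma_n$, and let $f_n$ be the largest eigenvalue of $H$ on $F_n$. It is attained at an extremal weight $\mu_n$. The eigenvalues of $H$ on $\mc M(Z_n)$ are at least $c_n$, so (F4) gives
\begin{equation}\label{eq:top}
\langle\mu_n,\lambda\rangle=f_n\geq c_n-O(1).
\end{equation}

Let $\xi\in\Lambda_G$. We claim that $\xi_s\in G\cdot\lambda$. Since $\Lambda_G$ is closed and invariant, it contains $\xi_s$. By Lemma \ref{lem:measure}(3), $\xi_s$ is conjugate to $\lambda$ under the complex group. It is therefore elliptic, and we may assume $\xi_s\in i\mf k^*$. Then $|\xi_s|=|\lambda|$. Apply Lemma \ref{lem:eigen} to a test element for $\xi_s$. We obtain $K$-types $F_n$ with $\mu=\lim\mu_n/t_n\in K\cdot\xi_s$. By (\ref{eq:top}), $\langle\mu,\lambda\rangle\geq|\lambda|^2$. As $|\mu|=|\lambda|$, this forces $\mu=\lambda$, which proves the claim.

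After conjugating, we may therefore assume $\xi=\lambda+e$, where $e\in i\mf l^*$ is nilpotent and small, and $e_0=e|_{\mf k}$ lies in $i\mf t^*$. Let $A$ be a test element for $\xi$, and take $F_n$ and $s_n$ from Lemma \ref{lem:eigen}(1). By Lemma \ref{lem:eigen}(2), $\mu=\lim\mu_n/t_n$ is $K$-conjugate to $\lambda+e_0$. So $\mu=w(\lambda+e_0)$ with $w$ in the finite group $N_K(\mf t)/Z_K(\mf t)$. If $w\lambda=\lambda$, then $\langle\mu,\lambda\rangle=|\lambda|^2$. If $w\lambda\neq\lambda$, then $\langle\mu,\lambda\rangle<|\lambda|^2$, because $e_0$ is small. Together with (\ref{eq:top}), this gives $f_n-c_n=o(t_n)$.

By (F4), $A_n$ has an eigenvector $w_n\in\mc M(Z_n)$ with eigenvalue $s_n$, lying in an $(L\cap K)$-type that occurs in $F_n\otimes\bigwedge^S(\mf k/\mf l\cap\mf k)_\C^*$. This type has size $O(t_n)$, and $H$ acts on it by at most $f_n+O(1)$. Hence $w_n\in U(\mf u)_{\leq m_n}\otimes Z_n^\#$ with $m_n=o(t_n)$. The weights of $U(\mf u)_{\leq m_n}$ have norm $O(m_n)$, so in fact $w_n\in U(\mf u)_{\leq m_n}\otimes Z_n^\#[Rt_n]$ for some $R$. By Lemma \ref{lem:verma} and Lemma \ref{lem:eigen}(2) for $L$, the symbol $a$ has a zero in $\Lambda_L$. That is, $\xi\in K\cdot\Lambda_L$.
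\end{proof}

Parabolic induction is easier. The next Proposition is a version for sequences of results in \cite{BV} and \cite{HW}.

\begin{proposition}\label{prop:par}
Let $P=MN$ be a parabolic subgroup with $M$ stable under $\theta$, and let $\tau_n$ be unitary representations of $M$. Then
$$\Lim(\Ind_P^G\tau_n,t_n)=K\cdot\bigl(\Lim(\tau_n,t_n)+i(\mf g/\mf p)^*\bigr).$$
\end{proposition}

\begin{proof}
Let $\tau$ be a unitary representation of $M$, extended trivially to $P$, and put $\pi=\Ind_P^G\tau$. As a function on $i\mf p^*$, we have $d_\tau(\eta)^2=|\eta|_{\mf n}|^2+d_{\tau|_M}(\eta|_{\mf m})^2$. It therefore suffices to prove
\begin{equation}\label{eq:par}
\min_{k\in K}d_\tau((k\cdot\xi)|_{\mf p})-C\leq d_\pi(\xi)\leq C\bigl(d_\tau(\xi|_{\mf p})+(1+|\xi|)^{1/2}\bigr)
\end{equation}
with $C$ independent of $\tau$ and $\xi$.

Smooth vectors of $\pi$ are smooth functions with $f(gp)=\tau'(p)^{-1}f(g)$, where $\tau'=\tau\otimes e^{\rho(\mf n)}$. For $Y\in\mf p$ and $k\in K$, we have $(\pi(\Ad(k)Y)f)(k)=\tau'(Y)f(k)$. Compute $\sum_j\|(\pi(X_j)f-\xi(X_j)f)(k)\|^2$ in an orthonormal basis extending one of $\Ad(k)\mf p$, and integrate over $K$. This gives the first inequality.

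For the second, put $t=1+|\xi|$ and fix $0\neq\psi\in C_c^\infty(\overline{\mf n})$. Given a smooth unit vector $v$ of $\tau$, let $f$ be supported in $\overline NP$ with
$$f(\exp Y)=F(Y):=e^{-\xi(Y)}\psi(t^{1/2}Y)v\qquad(Y\in\overline{\mf n}).$$
The norm of $f$ is a constant times the $L^2$ norm of $F$. For $X\in\mf g$ we have
$$(\pi(X)f)(\exp Y)=-\partial_{a(Y)}F(Y)+\tau'(b(Y))F(Y),$$
where $a(Y)\in\overline{\mf n}$ and $b(Y)\in\mf p$ are smooth in $Y$ and $a(0)+b(0)=X$. On the support of $F$ we have $|Y|=O(t^{-1/2})$, so $\xi(a(Y)+b(Y))=\xi(X)+O(t^{1/2})$. Differentiating $\psi$ also costs $O(t^{1/2})$. The remaining term is $(\tau'(b)-\xi(b))F$. Taking the infimum over $v$ gives the second inequality.
\end{proof}

\section{On Limit Sets and Orbits}

We begin with the existence of data. Two more known results are required.

\begin{enumerate}
\item[(F6)] Every $\sigma\in\widehat G$ is $\Ind_P^G(\tau\otimes e^\nu)$, where $\nu\in i\mf s^*$, the Levi factor of $P$ is $M=G(\nu)$, and $\tau\in\widehat M$ has real infinitesimal character (Theorem 16.10 of \cite{Kn}).

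\item[(F7)] Every $\sigma\in\widehat G$ is a subquotient of some $\mc L_{\mf q_1}(Z_1)$. Here $\mf q_1$ is defined by an element $\lambda_1\in i\mf k^*$, and $Z_1$ is irreducible with infinitesimal character $\lambda_1+\nu_1-\rho(\mf u_1)$, where $\nu_1$ is the continuous part of the Langlands parameter of $\sigma$ (Theorem 6.5.12 of \cite{Vo81}, Theorem 2.9 of \cite{SRV}). Since $\sigma$ is unitary, $|\operatorname{Re}\nu_1|\leq C_0$ for a constant depending only on $G$ (Lemma 2.4 of \cite{Ha}, Proposition 7.18 of \cite{SRV}).
\end{enumerate}

\begin{lemma}\label{lem:exist}
There is a constant $R_G$ such that every $\sigma\in\widehat G$ is $\pi(D)$ for a datum $D$ of depth at most $R_G$.
\end{lemma}

\begin{proof}
There are finitely many conjugacy classes of Levi subgroups. So by (F6) we may assume that $\sigma$ has real infinitesimal character. Then $\nu_1$ in (F7) is real, and $|\nu_1|\leq C_0$. On a fundamental Cartan subalgebra containing $\lambda_1$, choose a $\theta$-stable positive system making $\lambda_1$ dominant. Put $C_1=C_0\max_\alpha|\alpha|$. Let $\mf q\supset\mf q_1$ be the standard parabolic subalgebra whose Levi factor is generated by the simple roots with $\langle\lambda_1,\alpha\rangle\leq C_1$. It is $\theta$-stable, because $\theta$ fixes $\lambda_1$.

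The eigenvalues of $\ad\lambda_1$ exceed $C_1$ on $\mf u$, and they are bounded in terms of $G$ on $\mf l_\C$. Hence $\chi=\lambda_1+\nu_1$ is good for $\mf q$ and bounded on $[\mf l,\mf l]$. By (F2) and (F1), $\sigma=\mc L_{\mf q}(Z)$ for a composition factor $Z$ of $\mc L_{\mf q_1\cap\mf l_\C}(Z_1)$, and $Z$ is unitary.
\end{proof}

Much sharper results of this kind appear in \cite{DM}, but we do not need them.

Let $D=(\nu,\mf q,Z)$ be a datum. Since $Z$ is unitary with real infinitesimal character, $\lambda$ vanishes on the split part of the center of $\mf l$, so $\lambda\in i\mf k^*$. Also, $\lambda$ is the average of $\chi$ over the Weyl group of $\mf l$. Hence $\langle\lambda,\alpha\rangle>0$ for the roots in $\mf u$, and $G(\nu+\lambda)=L$.

Next, we need the geometric counterpart of Proposition \ref{prop:coh}.

\begin{lemma}\label{lem:geom}
Let $\lambda\in i\mf k^*$ and $L=G(\lambda)$. Let $\Omega_n\subset i\mf l^*$ be nonempty and $L$-invariant. Suppose the spectral radius of $\ad(\eta/t_n-\lambda)$ on $\mf g_\C$ tends to $0$, uniformly for $\eta\in\Omega_n$. Then $\Lim(G\cdot\Omega_n,t_n)=G\cdot\Lim(\Omega_n,t_n)$.
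\end{lemma}

\begin{proof}
The right side is clearly contained in the left. Suppose $g_n\cdot\eta_n/t_n\to\xi$ with $\eta_n\in\Omega_n$. Then $\ad\xi$ and $\ad\lambda$ have the same spectrum. Around each point of this spectrum draw a small circle. For almost all $n$, the Riesz projections of $\ad(g_n\cdot\eta_n/t_n)$ for these circles are the eigenprojections of $\ad(g_n\cdot\lambda)$. They converge, and therefore $g_n\cdot\lambda$ converges. The orbit $G\cdot\lambda$ is closed and homeomorphic to $G/L$. So $g_n=g_n'l_n$ with $l_n\in L$ and $g_n'\to g$. Thus $l_n\cdot\eta_n/t_n\to g^{-1}\cdot\xi$.
\end{proof}

\begin{theorem}\label{thm:seq}
If the data $D_n$ have bounded depth and $t_n\to\infty$, then
$$\Lim(\pi(D_n),t_n)=\Lim(\mc O(D_n),t_n).$$
\end{theorem}

\begin{proof}
Write $D_n=(\nu_n,\mf q_n,Z_n)$, $\sigma_n=\pi(D_n)$, and $\mc O_n=\mc O(D_n)$. We first treat the case $\nu_n=0$, by induction on $\dim G$. After conjugating by $K$, we may assume that $\mf q_n=\mf q$ and $\WF(Z_n)=\mc N$ do not depend on $n$.

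The center of $\mf g$ acts on $\sigma_n$ by a functional $\zeta_n$, and every point of $\mc O_n$ restricts to $\zeta_n$ on the center. If $\zeta_n$ is not $O(t_n)$, both limit sets are empty. Twisting $\sigma_n$ and $Z_n$ by a unitary character $\kappa_n$ of $G$ with $d\kappa_n=O(t_n)$ translates both limit sets by $\lim d\kappa_n/t_n$. The differentials of the unitary characters of $G$ that are trivial on the split center contain a lattice in $i$ times the dual of the compact center. So we may assume that $\zeta_n$ is bounded. Put $r_n=1+|\lambda_n|$. Because the depth is bounded, $r_n$ is comparable to $r(\sigma_n)$ and $r(\mc O_n)$.

\smallskip
\emph{Case 1: $r_n\to\infty$.} Put $\lambda'=\lim\lambda_n/r_n=\lim\chi_n/r_n$. It is nonzero and vanishes on the center of $\mf g$. It therefore defines a proper $\theta$-stable parabolic subalgebra $\mf q'=\mf l'_\C+\mf u'$ containing $\mf q$. By (F1) and (F2), $\sigma_n=\mc L_{\mf q'}(Z_n')$, where $Z_n'\in\widehat{L'}$ has the datum $(0,\mf q\cap\mf l'_\C,Z_n)$. This datum has the same depth as $D_n$, and its set of orbits is $\Omega_n-\rho(\mf u')$, where $\Omega_n=L'\cdot(\lambda_n+\mc N)$. Proposition \ref{prop:coh}, the induction hypothesis, and Lemma \ref{lem:geom} give, in turn,
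\begin{equation}\label{eq:topscale}
\Lim(\sigma_n,r_n)=G\cdot\Lim(Z_n',r_n)=G\cdot\Lim(\Omega_n,r_n)=\Lim(\mc O_n,r_n).
\end{equation}
By Lemma \ref{lem:rigid}(2), it follows that
\begin{equation}\label{eq:wfac}
\WF(\sigma_n)=\AC(\mc O_n)\quad\text{for almost all }n.
\end{equation}

Now compare $t_n$ with $r_n$. If $t_n/r_n$ has a finite, nonzero limit, the assertion is a rescaling of (\ref{eq:topscale}). If $t_n/r_n\to\infty$, it follows from (\ref{eq:wfac}) and Lemma \ref{lem:rigid}(1). Finally, suppose $t_n/r_n\to0$. The set (\ref{eq:topscale}) does not contain $0$, because $\lambda'\neq0$. So $d_{\sigma_n}(0)$ and $d_{\mc O_n}(0)$ are at least a constant times $r_n$, and both limit sets at scale $t_n$ are empty.

\smallskip
\emph{Case 2: $r_n$ is bounded.} By Lemma \ref{lem:rigid}(1), it suffices to prove $\WF(\pi(D))=\AC(\mc O(D))$ for a single datum $D=(0,\mf q,Z)$ with $\WF(Z)=\mc N$. This is trivial if $\mf u=0$, which covers the start of the induction. Otherwise put $D^k=(0,\mf q,Z_k)$, with $Z_k$ as in (F3). These data have constant depth, and $\mc O(D^k)=G\cdot(\lambda+2k\rho(\mf u)+\mc N)$. They fall under Case 1. So (\ref{eq:wfac}) gives $\WF(\pi(D^k))=\AC(\mc O(D^k))$ for some $k$. By (F3) and Lemma \ref{lem:tensor}, $\WF(\pi(D^k))=\WF(\pi(D))$.

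It remains to see that $\AC(G\cdot(\mu+\mc N))$ is constant as $\mu$ varies over the convex cone of elements of $i\mf k^*$ that are central in $\mf l$ and positive on the roots in $\mf u$. Suppose $\mu_n\to\mu$ in this cone. By Lemma \ref{lem:geom}, the sets $G\cdot(n\mu_n+\mc N)$ and $G\cdot(n\mu+\mc N)$ have the same limit set at scale $n$. By Lemma \ref{lem:rigid}(2), they have the same asymptotic cone for almost all $n$. Since $\mc N$ is a cone, this shows that the function is locally constant, and hence constant. The induction is complete.

\smallskip
Finally, let $\nu_n$ be arbitrary. After conjugating by $K$, we may assume that $P=MN$ does not depend on $n$. Put $\tau_n=\mc L_{\mf q_n}(Z_n)\otimes e^{\nu_n}$ and $\Omega_n=M\cdot(\nu_n+\lambda_n+\WF(Z_n))$. The case already proved, applied to $M$, and the argument on twisting give $\Lim(\tau_n,t_n)=\Lim(\Omega_n,t_n)$. For $\eta\in\Omega_n$, the eigenvalues of $\ad\eta$ on $\mf n_\C$ have the same imaginary parts as those of $\ad\nu_n$, and these are nonzero. So $\ad\eta$ is invertible on $\mf n_\C$, and therefore $N\cdot\eta=\eta+i(\mf g/\mf p)^*$. Since $G=KNM$, we get
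$$\mc O_n=K\cdot\bigl(\Omega_n+i(\mf g/\mf p)^*\bigr).$$
As $K$ is compact, the Theorem now follows from Proposition \ref{prop:par}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:lie} and Lemma \ref{lem:weak}, $\WF(\pi)=\SSp(\pi)$ is the union of the sets $\Lim(\sigma_n,t_n)$ over all sequences $\sigma_n\in\mc S$ and $t_n\to\infty$. By definition, $\AC(\bigcup_{\sigma\in\mc S}\mc O_\sigma)$ is the union of the sets $\Lim(\mc O_{\sigma_n},t_n)$ over the same sequences. These agree by Theorem \ref{thm:seq}.
\end{proof}

\section{Applications to Singular Representations}

We prove Corollary \ref{cor:singular}. First, the cone $i\mf g^*_{\mathrm{nc}}$ is closed. Indeed, suppose $\xi$ lies outside it. Then $\xi$ is semisimple, and $\mf l=\mf g(\xi)$ has compact derived algebra. Every point near $\xi$ is conjugate to a point $\eta\in i\mf l^*$ near $\xi$. Such an $\eta$ is semisimple with $\mf g(\eta)\subset\mf l$, so it also lies outside the cone.

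Now let $\sigma=\pi(D)\in\widehat G$, and suppose $[\mf l,\mf l]$ is compact. Then $Z$ is finite dimensional. By the Borel--Weil theorem and (F2), $\mc L_{\mf q}(Z)$ is cohomologically induced in the good range from a unitary character of a fundamental Cartan subgroup of $M$. It is therefore a fundamental series representation, so it is tempered, and $\chi$ is regular for $M$ (see Chapter XI of \cite{KV}). It follows that $\sigma$ is tempered. Its infinitesimal character $\chi+\nu$ is regular, because it pairs nonreally with every root outside $\mf m$. Thus $\sigma\in\Gtemp$.

Consequently, $\sigma\in\widehat G_s$ implies $\mc O_\sigma\subset i\mf g^*_{\mathrm{nc}}$. Theorem \ref{thm:main}, with $\mc S=\widehat G_s\cap\supp\pi$, gives the inclusion in the Corollary.

For the equality, let $\mc S_0\subset\widehat G_s$ consist of the representations with singular infinitesimal character. It is closed, being the set annihilated by the discriminant in the center of $U(\mf g_\C)$. Let $\pi$ be the direct sum of a countable dense subset of $\mc S_0$, so that $\supp\pi=\mc S_0$. Take $\xi\in i\mf g^*_{\mathrm{nc}}$. After conjugating, write $\xi=\nu+\lambda+e$ with commuting $\nu\in i\mf s^*$, $\lambda\in i\mf k^*$, and $e$ nilpotent. Put $M=G(\nu)$ and $L=G(\nu+\lambda)$, and let $\mf q\subset\mf m_\C$ be defined by $\lambda$.

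Let $P_0=M_0A_0N_0$ be a minimal parabolic subgroup of $L$. By Proposition \ref{prop:par}, the wave front set of $\Ind_{P_0}^L\mathbf 1$ is the whole nilpotent cone of $i\mf l^*$. So some irreducible summand $Z$ has $e\in\WF(Z)$. The infinitesimal character of $Z$ is $(\rho_{M_0},0)$, which is real. We claim that it is singular.

Since $[\mf l,\mf l]$ is noncompact, $\mf l$ has a Levi subalgebra of semisimple real rank one containing $\mf m_0+\mf a_0$. Consider its noncompact simple ideal. If this ideal has a compact Cartan subalgebra, then its maximally split Cartan subalgebra has a real root, and that root is orthogonal to $(\rho_{M_0},0)$. Otherwise the ideal is $\mf{so}(2r+1,1)$, and the infinitesimal character restricts to $(r-1,\dots,1,0,0)$, which is singular. This proves the claim.

Choose unitary characters $\kappa_n$ of $L$, trivial on its split center, with $d\kappa_n=n\lambda+O(1)$. For large $n$, the triples $D_n=(n\nu,\mf q,Z\otimes\kappa_n)$ are data of constant depth, and $\xi\in\Lim(\mc O(D_n),n)$. Every constituent of $\pi(D_n)$ lies in $\mc S_0$, so $d_\pi\leq d_{\pi(D_n)}$ by Lemma \ref{lem:weak}. Theorems \ref{thm:seq} and \ref{thm:lie} give $\xi\in\WF(\pi)$. The Corollary follows.

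\section{Applications to Induction and Restriction Problems}

Theorem 1.1 of \cite{HHO} and Proposition 1.5 of \cite{How} state, respectively, that
\begin{equation}\label{eq:lower}
\WF(\Ind_H^G\tau)\supset\overline{G\cdot\pr^{-1}(\WF(\tau))},\qquad\WF(\pi|_H)\supset\pr(\WF(\pi)).
\end{equation}
Together with Theorem \ref{thm:main}, these give the inclusion in Corollary \ref{cor:induced} and all of Corollary \ref{cor:restricted}. The equality in Corollary \ref{cor:induced} follows from Theorem \ref{thm:main} and the next Proposition.

\begin{proposition}
If $H$ is any closed subgroup of a Lie group $G$, then
$$\WF(L^2(G/H))=\overline{G\cdot i(\mf g/\mf h)^*}.$$
\end{proposition}

Harris and Weich proved this when $G/H$ has an invariant density, and under some other hypotheses (Theorems 2.1--2.3 of \cite{HW}). As in their proof, we differentiate at each point along its stabilizer.

\begin{proof}
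One inclusion is (\ref{eq:lower}) with $\tau$ trivial. For the other, put $\pi=L^2(G/H)$ and $\Omega=G\cdot i(\mf g/\mf h)^*$. A smooth vector $f$ of $\pi$ is a smooth half density, by the Sobolev lemma. If $Y$ lies in the stabilizer $\mf g_x$ of a point $x$, then $(\pi(Y)f)(x)$ is a \emph{real} multiple of $f(x)$, while $\xi(Y)$ is imaginary. Using an orthonormal basis that extends one of $\mf g_x$, we get
$$\sum_j|(\pi(X_j)f-\xi(X_j)f)(x)|^2\geq\bigl|\xi|_{\mf g_x}\bigr|^2|f(x)|^2\geq\dist(\xi,\Omega)^2|f(x)|^2.$$
Integration gives $d_\pi(\xi)\geq\dist(\xi,\Omega)$. Since $\Omega$ is a cone, Theorem \ref{thm:lie} yields $\WF(\pi)\subset\overline\Omega$.
\end{proof}

\end{document}
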